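\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\LL}{\mathcal{L}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Characters of even order]{Non-vanishing of Dirichlet $L$-functions of fixed even order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r\geq 4$ be even. We prove unconditionally that $L(\frac12,\chi)\neq 0$ for a positive proportion of the primitive Dirichlet characters of order $r$, ordered by conductor. For quartic characters the proportion exceeds $13\%$. It follows that a positive proportion of the Dirichlet $L$-functions with coefficients in any given number field do not vanish at the central point. The proof builds on Soundararajan's work on quadratic characters and on Heath-Brown's quadratic large sieve.
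\end{abstract}

\maketitle

\section{Introduction}

It is widely believed that a Dirichlet $L$-function never vanishes at the central point. For quadratic characters this is a conjecture of Chowla \cite{Chowla}. Balasubramanian--Murty \cite{BM} and Iwaniec--Sarnak \cite{IS} proved that $L(\frac12,\chi)\neq0$ for a positive proportion of the characters to a large prime modulus. Such results say nothing about characters of a fixed order, of which there are only $Q^{1+o(1)}$ with conductor up to $Q$. For order $2$, Soundararajan \cite{Sound} proved non-vanishing for at least $\frac78$ of the characters $\leg{8d}{\cdot}$ with $d$ odd, positive and square-free.

For a fixed order $r\geq3$ much less is known. Baier--Young \cite{BY} found $\gg Q^{\frac67-\eps}$ cubic characters of conductor at most $Q$ with $L(\frac12,\chi)\ne0$. Gao--Zhao \cite{GZ} obtained a positive proportion in cubic and quartic families under the generalized Riemann hypothesis; see also Hong \cite{Hong1,Hong2} for related recent work. Unconditional positive proportions have been obtained for Hecke characters when the ground field contains enough roots of unity. This was done by David--de Faveri--Dunn--Stucky \cite{DFDS} for $r=3$ over $\mathbb Q(\sqrt{-3})$, by Castillo--de Faveri--Dunn \cite{CFD} for $r=4$ over $\mathbb Q(i)$, and by Diaconu--Ion--Pa\c{s}ol--Popa \cite{DIPP} for every $r$ over fields containing the $2r$-th roots of unity. As far as we know, no unconditional positive proportion has been obtained over $\mathbb Q$ for any $r\geq3$. In this paper we obtain one for every even $r$.

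Throughout, $r\geq4$ is a fixed even integer, $\tau$ is the divisor function, and
\[
\nu:=\tau(r)-2\geq1,\qquad h:=2r^2 .
\]
Let $\mathcal F_r(Q)$ be the set of all primitive Dirichlet characters of order $r$ and conductor at most $Q$. For $\frac12\leq\alpha\leq1$ put
\[
\kappa(\alpha):=\max\left(\frac{2\alpha-1}{2\alpha+1},\ \frac{5\alpha-3}{5\alpha-1}\right).
\]

\begin{thm}\label{main-thm}
We have
\[
\liminf_{Q\to\infty}\frac{\#\{\chi\in\mathcal F_r(Q):L(\frac12,\chi)\neq0\}}{\#\mathcal F_r(Q)}
\geq c_r:=\nu\int_{1/2}^1(1-\alpha)^{\nu-1}\kappa(\alpha)\,d\alpha>0 .
\]
In particular $c_4=\frac12-\log\frac76-\frac25\log\frac{12}7=0.1302\ldots$ and $c_6=c_8=0.0425\ldots$.
\end{thm}

The number of roots of unity in a number field is always even. Hence Soundararajan's positive proportion extends from rational coefficients to every coefficient field.

\begin{cor}\label{cor}
Let $E$ be a number field. Then $L(\frac12,\chi)\neq0$ for a positive proportion of the primitive Dirichlet characters with values in $E$, ordered by conductor.
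\end{cor}

Our method does not treat characters of odd order on their own. Nor does it treat the quartic characters with $\chi^2$ primitive, as in \cite{Hong2}, which have density zero in $\mathcal F_4(Q)$.

The proof rests on the following decomposition. A primitive character is a product of primitive characters of prime power conductor, which we call its components. Let $\Psi$ be the set of primitive characters $\psi$ with $\operatorname{lcm}(2,\operatorname{ord}\psi)=r$ that have no quadratic component at any prime $p\nmid r$. We always write $q$ for the conductor of $\psi$. For odd $d>0$ let $\chi_d:=\leg{\cdot}{d}$ be the Jacobi symbol. Every primitive character of order $r$ is uniquely of the form
\begin{equation}\label{equ:decomp}
\chi=\psi\chi_d,\qquad \psi\in\Psi,\quad d\text{ square-free},\quad (d,rq)=1,
\end{equation}
and has conductor $qd$. Conversely, each such product with $d>1$ has order $r$. For a given $\psi$, the admissible $d$ have density
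\[
\rho(q):=\frac6{\pi^2}\prod_{p\mid rq}\frac p{p+1}.
\]
A single $\psi$ accounts for a negligible part of $\mathcal F_r(Q)$, and so do all $\psi$ with $q\le Q^{o(1)}$ together. However, we shall see that $d>q$ for a proportion $2^{-\nu}$ of the family. We therefore study the quadratic twists of $\psi$ uniformly for $q$ almost as large as $d$.

We call $\psi\in\Psi$ \emph{regular} if $q>h$ and $L(s,\psi^2)$ has no zero in the disc $|s-1|\leq\frac1{20}$. Almost all $\psi$ are regular by Lemma \ref{lem:regular} below.

\begin{thm}\label{thm-twist}
Fix $\delta>0$. Let $\psi\in\Psi$ be regular, and suppose that
\[
\alpha:=\frac{\log D}{\log qD}\geq\frac12+\delta .
\]
Then the number of square-free $d\leq D$ with $(d,rq)=1$ and $L(\frac12,\psi\chi_d)\neq0$ is at least $(\kappa(\alpha)-o(1))\rho(q)D$ as $D\to\infty$, uniformly in $\psi$.
\end{thm}

Uniformity in $q$ was considered earlier by Hoffstein--Kontorovich \cite{HK} and Dahl \cite{Dahl}, who bounded the first non-vanishing quadratic twist.

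We deduce Theorem \ref{thm-twist} from three mollified moments. Put
\[
Q:=qD,\qquad \LL:=\log Q,\qquad Y:=Q^\theta .
\]
Fix a smooth compactly supported function $P:\mathbb R\to\mathbb R$ with $P(0)=1$ and $P(x)=0$ for $x\geq1$. Let $L_r(s,\chi)$ denote $L(s,\chi)$ without its Euler factors at the primes dividing $r$, and set
\[
M(\chi):=\sum_{(\ell,r)=1}\frac{\mu(\ell)\chi(\ell)}{\ell^{1/2}}P\left(\frac{\log\ell}{\log Y}\right),
\qquad X(d):=L_r(\tfrac12,\psi\chi_d)M(\psi\chi_d).
\]
Fix a reduced residue class $v$ modulo $h$ and a non-zero smooth function $\Phi\geq0$ supported in $[1,2]$. Write $\tilde\Phi(s):=\int_0^\infty\Phi(x)x^{s-1}dx$ and
\[
\langle F\rangle:=\frac1{\mathcal N}\sum_{\substack{d\equiv v\ (\mathrm{mod}\ h)\\(d,q)=1}}\mu^2(d)F(d)\Phi\left(\frac dD\right),
\qquad \mathcal N:=\frac{\rho(q)}{\phi(h)}\tilde\Phi(1)D .
\]

\begin{thm}\label{thm-moments}
Fix $\eta>0$. Let $\psi\in\Psi$ be regular, and let $\alpha=\log D/\log Q$. If $\eta\leq\theta\leq\alpha-\frac12-\eta$, then
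\begin{align}
\langle X\rangle&=1+O(\LL^{-\frac1{10}}),\label{equ:first}\\
\langle|X|^2\rangle&=1+\frac1\theta\int_0^1P'(x)^2dx+O(\LL^{-\frac1{10}}).\label{equ:second}
\end{align}
In the smaller range $\eta\leq\theta\leq\frac{5\alpha-3}4-\eta$ we also have
\begin{equation}\label{equ:square}
\langle X^2\rangle=1+O(\LL^{-\frac1{10}}).
\end{equation}
The implied constants depend only on $r,\eta,P$ and $\Phi$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{main-thm} and \ref{thm-twist} and Corollary \ref{cor}]
Let $J:=\int_0^1P'(x)^2dx$. By the Cauchy--Schwarz inequality, \eqref{equ:first} and \eqref{equ:second},
\[
\langle \mathbf 1_{X\neq0}\rangle\geq\frac{\theta}{\theta+J}-o(1),\qquad \theta=\alpha-\tfrac12-\eta .
\]
When $\alpha\geq\frac23$ we apply the same inequality to $\Re X$ instead. This amounts to using the two-piece mollifier of Michel--VanderKam \cite{MV}. Since $2(\Re X)^2=|X|^2+\Re (X^2)$, it gives
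\[
\langle \mathbf 1_{X\neq0}\rangle\geq\frac{2\theta}{2\theta+J}-o(1),\qquad \theta=\tfrac{5\alpha-3}4-\eta .
\]
We may take $\eta$ arbitrarily small, $J$ arbitrarily close to $1$, and $\Phi\leq1$ with $\tilde\Phi(1)$ arbitrarily close to $1$. Sum over $v$, and use these bounds with $D/2,D/4,\dots,D/2^i$ in place of $D$, where $i$ is large and fixed. This changes $\alpha$ by $o(1)$, and Theorem \ref{thm-twist} follows.

Now apply Theorem \ref{thm-twist} with $D=Q/q$ to each regular $\psi$ with $q\leq Q^{\frac12-\delta}$. By Lemma \ref{lem:regular}, the sum of $1/q$ over the irregular $\psi$ converges. Hence, by \eqref{equ:decomp} and Lemma \ref{lem:count}, the number of $\chi\in\mathcal F_r(Q)$ with $L(\frac12,\chi)\neq0$ is at least
\[
Q\sum_{\substack{\psi\in\Psi\\ q\leq Q^{1/2-\delta}}}\frac{\rho(q)}q\,\kappa\left(1-\frac{\log q}{\log Q}\right)-o(Q\LL^\nu).
\]
By Lemma \ref{lem:count} and partial summation, this equals
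\[
\left(\nu\int_{1/2+\delta}^1(1-\alpha)^{\nu-1}\kappa(\alpha)\,d\alpha+o(1)\right)\#\mathcal F_r(Q).
\]
Letting $\delta\to0$ gives Theorem \ref{main-thm}.

For Corollary \ref{cor}, the case where the only roots of unity in $E$ are $\pm1$ is \cite{Sound}. Otherwise let $r$ be their number. The primitive characters of order $r'$ and conductor at most $Q$ number $O(Q\LL^{\tau(r')-2})$ (see \cite{FMS}). So the proper divisors $r'$ of $r$ contribute $o(\#\mathcal F_r(Q))$, and Theorem \ref{main-thm} applies.
\end{proof}

It remains to prove Theorem \ref{thm-moments}. As in \cite{Sound,SY}, we insert an approximate functional equation, detect square-free $d$ by M\"obius inversion, and apply Poisson summation when the M\"obius variable is small. The zero frequency gives the main terms. The other frequencies lead to a new family of quadratic twists of $\psi$. We show that the mollifier reappears in this family, and we apply the quadratic large sieve to its product with the $L$-function. This is what allows the full range $\alpha>\frac12$. The terms where the M\"obius variable is large are returned to square-free $d$ and bounded by the same mean value estimate.

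In what follows $\eps$ is an arbitrarily small positive number that may change from line to line. Implied constants may depend on $\eps,r,\eta,P,\Phi$, but not on $\psi$.

\section{Preliminary lemmas}

For $\psi\in\Psi$ let $q'$ be the largest divisor of $q$ coprime to $r$. Since $\psi^r$ is principal, $q'$ is square-free and $q/q'$ divides $h$. The components of $\psi$ at the primes dividing $q'$ are not real. If $\psi$ is regular, then $q'>1$.

We begin by counting the family. The order of magnitude of $\#\mathcal F_r(x)$ is well known \cite{FMS}, but we need the two constants below to agree.

\begin{lem}\label{lem:count}
There is a constant $C=C(r)>0$ such that, as $x\to\infty$,
\[
\sum_{\substack{\psi\in\Psi\\q\leq x}}\frac{\rho(q)}q\sim C(\log x)^\nu,\qquad \#\mathcal F_r(x)\sim Cx(\log x)^\nu .
\]
\end{lem}

\begin{proof}
Let $w(q)=\prod_{p\mid q'}w_p$, where $w_p>0$ and $w_p=1+O(p^{-3/4})$. Let $r'$ be an even divisor of $r$. Sum $w(q)q^{-s}$ over the primitive characters of order dividing $r'$ that have no quadratic component at any $p\nmid r$. The result is a Dirichlet polynomial with positive coefficients times
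\[
\prod_{p\nmid r}\left(1+\frac{w_p\,((r',p-1)-2)}{p^s}\right).
\]
Here $(r',p-1)-2$ is the sum of $\phi(e)$ over the divisors $e>2$ of $r'$ with $p\equiv1\pmod e$. So the series is the product of the Dedekind zeta functions of the $e$-th cyclotomic fields, for $e\mid r'$ and $e>2$, and a function holomorphic in $\Re(s)>\frac12$ and positive at $s=1$.

By Delange's Tauberian theorem \cite{Delange}, the sum of its coefficients up to $x$ is asymptotic to a positive multiple of $x(\log x)^{\tau(r')-3}$ if $r'>2$. It is bounded if $r'=2$. The proper even divisors of $r$ are thus negligible, and
\begin{equation}\label{equ:delange}
\sum_{\psi\in\Psi,\ q\leq x}w(q)\sim C_wx(\log x)^{\nu-1},\qquad C_w>0 .
\end{equation}
Taking $w_p=p/(p+1)$ and summing by parts gives the first assertion.

The indicator function of the square-free integers coprime to $rq$ is $1*b$, where $\sum b(n)n^{-s}=\prod_{p\mid rq}(1-p^{-s})\prod_{p\nmid rq}(1-p^{-2s})$. Since $\lfloor t\rfloor=t+O(t^{3/4})$ for all $t>0$, the number of such integers up to $x/q$ is
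\[
\rho(q)\frac xq+O\Big(\Big(\frac xq\Big)^{\frac34}\prod_{p\mid q'}(1+p^{-\frac34})\Big).
\]
The term $d=1$ may be absorbed in the error. We sum over $\psi\in\Psi$ with $q\leq x$. By \eqref{equ:delange} the errors contribute $O(x(\log x)^{\nu-1})$, and the second assertion follows from \eqref{equ:decomp}.
\end{proof}

\begin{lem}\label{lem:regular}
The number of irregular $\psi\in\Psi$ with $q\leq x$ is $O(x^{1/2})$. If $\psi$ is regular, then
\[
\frac{L'}L(s,\psi^{\pm2})\ll(\log q)^{\frac45}\qquad\text{for }|s-1|\leq\tfrac1{200}.
\]
\end{lem}

\begin{proof}
By the zero density estimate \cite[Theorem 12.2]{Montgomery}, only $O(x^{1/3})$ primitive characters of conductor at most $x$ have an $L$-function vanishing somewhere in $|s-1|\leq\frac1{20}$. The primitive character inducing $\psi^2$ determines $q'$, and it determines $\psi$ up to a real character modulo $hq'$. This leaves $O(x^\eps)$ choices for $\psi$ and proves the first assertion.

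Let $\psi$ be regular and $s_0=\frac{101}{100}$. In the disc $|s-s_0|\leq\frac4{100}$ the function $L(s,\psi^{\pm2})$ is $O(q)$ and has no zero. Its logarithm is $O(1)$ for $|s-s_0|\leq\frac1{200}$ by the Euler product. It is $O(\log q)$ for $|s-s_0|\leq\frac3{100}$ by the Borel--Carath\'eodory theorem. Since $\log4/\log6<\frac45$, the three circles theorem shows that it is $O((\log q)^{4/5})$ for $|s-s_0|\leq\frac2{100}$. Cauchy's formula completes the proof.
\end{proof}

Next we record the approximate functional equations. Let $j\in\{1,2\}$ and $\bpsi=(\psi_1,\dots,\psi_j)$ with $\psi_i\in\{\psi,\bar\psi\}$. Let $d\equiv v\pmod h$ be positive and coprime to $q$, but not necessarily square-free. Define $\mathfrak a\in\{0,1\}$ by $\psi\chi_d(-1)=(-1)^{\mathfrak a}$, and put
\[
\gamma(s):=\pi^{-\frac s2}\frac{\Gamma(\frac14+\frac{\mathfrak a+s}2)}{\Gamma(\frac14+\frac{\mathfrak a}2)},\qquad
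H(s):=\gamma(s)^j\prod_{i\leq j}\prod_{p\mid r}\frac{1-\psi_i\chi_d(p)p^{-\frac12}}{1-\psi_i\chi_d(p)p^{-\frac12-s}} .
\]
By quadratic reciprocity, $H$ depends on $d$ only through $v$. It is holomorphic for $\Re(s)>-\frac12$, it decays exponentially in vertical strips there, uniformly in $\psi$, and $H(0)=1$. For $T>0$ set
\begin{equation}\label{equ:I}
I_{\bpsi}(d;T):=\frac1{2\pi i}\int_{(2)}\prod_{i\leq j}L_r(\tfrac12+s,\psi_i\chi_d)\left(\frac{Td}D\right)^sH(s)\frac{ds}s .
\end{equation}

\begin{lem}\label{lem:AFE}
If moreover $d$ is square-free, then
\begin{align*}
L_r(\tfrac12,\psi\chi_d)&=I_{(\psi)}(d;Q^{1+\eta})+O(Q^{-10}),\\
|L_r(\tfrac12,\psi\chi_d)|^2&=2I_{(\psi,\bar\psi)}(d;Q),\\
L_r(\tfrac12,\psi\chi_d)^2&=I_{(\psi,\psi)}(d;Qq^{\frac12})+\epsilon_0\,\psi^2(d)\,I_{(\bar\psi,\bar\psi)}(d;Qq^{-\frac12}),
\end{align*}
where $|\epsilon_0|=1$ and $\epsilon_0$ depends only on $\psi$ and $v$.
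\end{lem}

\begin{proof}
The characters $\psi_i\chi_d$ are primitive modulo $qd$. Let $\epsilon(\cdot)$ denote the root number. For every $B>0$, the functional equation gives, as in \cite[Theorem 5.3]{IK},
\begin{align*}
\prod_iL(\tfrac12,\psi_i\chi_d)=\frac1{2\pi i}\int_{(2)}\Big(&B^s\prod_iL(\tfrac12+s,\psi_i\chi_d)\\
&+B^{-s}\prod_i\epsilon(\psi_i\chi_d)L(\tfrac12+s,\bar\psi_i\chi_d)\Big)(qd)^{\frac{js}2}\gamma(s)^j\frac{ds}s .
\end{align*}
Take $B=(qd)^{1/2}Q^\eta$, $B=1$ and $B=q^{1/2}$ respectively, and remove the Euler factors at $p\mid r$. In the first case the second term is negligible, as we see by moving the contour far to the right. In the second case the product of the root numbers is $1$. In the third case the multiplicativity of Gauss sums gives $\epsilon(\psi\chi_d)^2=\epsilon(\psi)^2\psi^2(d)$.
\end{proof}

Write $e(x):=e^{2\pi ix}$. For odd $m>0$ let $\epsilon_m$ be $1$ or $i$ according as $m\equiv1$ or $3\pmod4$, and put
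\[
G_k(m):=\bar\epsilon_m\sum_{x\ (\mathrm{mod}\ m)}\leg xme\left(\frac{kx}m\right).
\]
The following facts are contained in \cite[Lemma 2.3]{Sound}.

\begin{lem}\label{lem:Gauss}
The function $G_k(m)$ is multiplicative in $m$, and $|G_k(m)|\leq m$. We have $G_0(m)=\phi(m)$ if $m$ is a square, and $G_0(m)=0$ otherwise. If $k\neq0$, then $G_k(p^\beta)=0$ for $\beta\geq\operatorname{ord}_p(k)+2$. If $p\nmid k$, then $G_k(p)=\leg kp\sqrt p$.
\end{lem}

\begin{lem}\label{lem:Poisson}
Let $h,f,m$ be pairwise coprime. Let $\omega$ be a primitive character modulo $f$ with Gauss sum $\mathfrak g(\omega)$. Let $F$ be smooth and compactly supported, and put $\hat F(y):=\int F(x)e(-xy)dx$. Then for $Z>0$ and any integer $v_1$,
\begin{align*}
\sum_{d\equiv v_1\ (\mathrm{mod}\ h)}\omega(d)\leg dmF\left(\frac dZ\right)
={}&\frac{Z\mathfrak g(\omega)}{hfm}\,\omega(hm)\leg{hf}m\epsilon_m\\
&\times\sum_{k\in\mathbb Z}\bar\omega(k)\,e\left(\frac{kv_1\overline{fm}}h\right)G_k(m)\hat F\left(\frac{kZ}{hfm}\right).
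\end{align*}
\end{lem}

\begin{proof}
Apply Poisson summation modulo $hfm$, and factor the complete sum by the Chinese remainder theorem. The factors modulo $h$, $f$ and $m$ are $e(kv_1\overline{fm}/h)$, $\bar\omega(k)\omega(hm)\mathfrak g(\omega)$ and $\leg{hf}m\epsilon_mG_k(m)$.
\end{proof}

Let $\sum^\flat$ denote a sum over fundamental discriminants, including $1$, and let $\xi_k:=\leg k\cdot$ be the Kronecker symbol. Heath-Brown's quadratic large sieve \cite[Corollary 2]{HB} implies that, if $a_n\ll\tau(n)n^{-1/2}$, then
\begin{equation}\label{equ:HB}
\sideset{}{^\flat}\sum_{|k|\leq K}\Big|\sum_{n\leq N}a_n\xi_k(n)\Big|^2\ll(KN)^\eps(K+N).
\end{equation}
We use it in the following form.

\begin{lem}\label{lem:mean}
Let $\lambda$ be a non-real character modulo $q_1$, not necessarily primitive. Let $K,Y\geq1$ and $b_\ell\ll\ell^{-1/2}$. For $\frac12\leq\Re(s)\leq2$ we have
\[
\sideset{}{^\flat}\sum_{|k|\leq K}\Big|L(s,\lambda\xi_k)\sum_{\ell\leq Y}b_\ell\xi_k(\ell)\Big|^2\ll(q_1KY)^\eps|s|\left(K+(q_1K)^{\frac12}Y\right).
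\]
\end{lem}

\begin{proof}
All these $L$-functions are entire, since $\lambda$ is not real. On $\Re(s)=2$ the bound follows from \eqref{equ:HB}. By duality and the Phragm\'en--Lindel\"of principle, it remains to treat $\Re(s)=\frac12$.

Factor $k=k'k''$ into fundamental discriminants, with $k'\mid 8q_1$ and $(k'',2q_1)=1$. There are $O(q_1^\eps)$ choices for $k'$ and the sign of $k''$, and we fix one. Let $\lambda^*$ be the primitive character inducing $\lambda\xi_{k'}$. Then $\lambda^*\xi_{k''}$ is primitive of conductor at most $8q_1K$, and $L(s,\lambda\xi_k)\ll q_1^\eps|L(s,\lambda^*\xi_{k''})|$.

The two sums in the approximate functional equation \cite[Theorem 5.3]{IK} have the same modulus. Truncate them at $U=(q_1K|s|)^{1/2+\eps}$, and write the weight as a Mellin integral. This gives
\[
L(s,\lambda^*\xi_{k''})\ll1+U^\eps\int_{-\infty}^\infty\Big|\sum_{n\leq U}\frac{\lambda^*\xi_{k''}(n)}{n^{s+\eps+it}}\Big|e^{-|t|}dt .
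\]
The product of the sums over $n$ and $\ell$ has the shape required in \eqref{equ:HB}, with $N=UY$ and coefficients independent of $k''$. The lemma follows from the Cauchy--Schwarz inequality in $t$ and \eqref{equ:HB}.
\end{proof}

\section{Setup of the problem}

From now on $\psi$ is regular. By Lemma \ref{lem:AFE}, we must study
\[
S:=\sum_{\substack{d\equiv v\ (\mathrm{mod}\ h)\\(d,q)=1}}\mu^2(d)\psi^u(d)\,I_{\bpsi}(d;T)\prod_{i\leq j}M(\psi_i'\chi_d)\,\Phi\left(\frac dD\right)
\]
in the following four cases. The last column defines a modulus $f$.
\[
\begin{array}{c|ccccc}
\text{Case}&\bpsi&\bpsi'&u&T&f\\ \hline
\mathrm{I}&(\psi)&(\psi)&0&Q^{1+\eta}&1\\
\mathrm{II}&(\psi,\bar\psi)&(\psi,\bar\psi)&0&Q&1\\
\mathrm{III}&(\psi,\psi)&(\psi,\psi)&0&Qq^{1/2}&1\\
\mathrm{IV}&(\bar\psi,\bar\psi)&(\psi,\psi)&2&Qq^{-1/2}&q'
\end{array}
\]
Indeed,
\begin{equation}\label{equ:relation}
\mathcal N\langle X\rangle=S^{\mathrm I}+O(1),\qquad
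\mathcal N\langle|X|^2\rangle=2S^{\mathrm{II}},\qquad
\mathcal N\langle X^2\rangle=S^{\mathrm{III}}+\epsilon_0S^{\mathrm{IV}}.
\end{equation}
We assume $\theta\leq\alpha-\frac12-\eta$ in Cases I and II, and $\theta\leq\frac{5\alpha-3}4-\eta$ in Cases III and IV. Since $D=Q^\alpha$ and $q=Q^{1-\alpha}$, in every case
\begin{equation}\label{equ:sizes}
Q\ll Tf,\qquad (Tf)^{\frac12}Y\leq DQ^{-\frac\eta2}.
\end{equation}

Insert $\mu^2(d)=\sum_{a^2\mid d}\mu(a)$ and write $S=S_N+S_R$, where $S_N$ contains the terms with $a\leq A$ and $S_R$ those with $a>A$. The parameter $A\in[1,Q]$ will be chosen in Section \ref{sec:proof}.

In Cases I--III we also remove the condition $(d,q')=1$ from $S_N$ by M\"obius inversion over $e\mid(d,q')$, and we let $\omega$ be the character modulo $1$. In Case IV we let $\omega$ be the part of $\psi^2$ modulo $q'$. It is primitive, and $\psi^2(d)$ is a constant multiple of $\omega(d)$ for $d\equiv v\pmod h$. For odd $m$, quadratic reciprocity gives $\chi_d(m)=\leg{\pm d}m$, with the sign determined by $v$.

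Expand the $L$-functions and mollifiers, with summation variables $\bn=(n_i)$ and $\bl=(\ell_i)$. Throughout we write
\[
n:=\prod_in_i,\quad m:=\prod_in_i\ell_i,\quad
B(\bn,\bl):=\prod_i\psi_i(n_i)\mu(\ell_i)\psi_i'(\ell_i)P\left(\frac{\log\ell_i}{\log Y}\right),
\]
and $\Phi_s(x):=x^s\Phi(x)$. Replacing $d$ by $a^2ed$, we obtain
\begin{equation}\label{equ:SN}
\begin{split}
S_N=\sum_{\substack{a\leq A\\(a,rq)=1}}\sum_{e\mid q'/f}&\frac{\beta(a,e)}{2\pi i}\int_{(2)}\sum_{\substack{\bn,\bl\\(m,arq)=1}}\frac{B(\bn,\bl)}{m^{1/2}n^s}\leg{\pm e}m\\
&\times\sum_{a^2ed\equiv v\ (\mathrm{mod}\ h)}\omega(d)\leg dm\Phi_s\left(\frac{a^2ed}D\right)T^sH(s)\frac{ds}s .
\end{split}
\end{equation}
Here $|\beta(a,e)|\leq1$, and $\beta(a,e)=\mu(a)\mu(e)$ in Cases I--III. Apply Lemma \ref{lem:Poisson} to the sum over $d$, with $Z=D/(a^2e)$. The resulting sums and integral converge absolutely on $\Re(s)=2$. Separating the frequency $k=0$, we have
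\begin{equation}\label{equ:split}
S=S_N(k=0)+S_N(k\neq0)+S_R .
\end{equation}
These three terms are treated in Sections \ref{sec:zero}, \ref{sec:nonzero} and \ref{sec:tail}.

\section{Evaluation of $S_N(k=0)$}\label{sec:zero}

\begin{lem}\label{lem:zero}
In Case IV we have $S_N(k=0)=0$. In the other cases
\[
S_N(k=0)=\mathcal N\big(\mathfrak m+O(\LL^{-\frac1{10}})\big)+O(Q^\eps D/A),
\]
where $\mathfrak m=1$ in Cases I and III, and $2\mathfrak m=1+\frac1\theta\int_0^1P'(x)^2dx$ in Case II.
\end{lem}

\begin{proof}
In Case IV we have $f=q'>1$, so $\omega(0)=0$.

In the other cases, Lemma \ref{lem:Gauss} gives
\begin{align*}
S_N(k=0)=\frac{D\phi(q')}{hq'}\frac1{2\pi i}\int_{(\eps)}&\sum_{\substack{m=\square\\(m,rq)=1}}\frac{B(\bn,\bl)}{m^{1/2}n^s}\frac{\phi(m)}m\\
&\times\sum_{\substack{a\leq A\\(a,rqm)=1}}\frac{\mu(a)}{a^2}\,\tilde\Phi(1+s)T^sH(s)\frac{ds}s .
\end{align*}
We were able to move the contour because $m$ is a square and $\ell_i\leq Y$. On the new line the sum over $\bn,\bl$ converges absolutely and is $O(Q^\eps)$. Hence we may complete the sum over $a$ with an error $O(Q^\eps D/A)$. Note that
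\[
\frac{\phi(q')}{hq'}\frac{\phi(m)}m\prod_{p\nmid rqm}\left(1-\frac1{p^2}\right)=\frac{\rho(q)}{\phi(h)}\prod_{p\mid m}\frac p{p+1}.
\]

We handle the smooth weights as in the Selberg sieve calculations of \cite{Polymath}. The function
\[
\mathcal P(z):=\int_0^\infty P\left(\frac{\log x}{\log Y}\right)x^{z-1}dx
\]
is entire. For $\Re(z)\geq0$ and every $C>0$, integration by parts gives
\begin{equation}\label{equ:P}
\mathcal P(z)\ll_C Y^{\Re(z)}(1+|z|\log Y)^{-C}\log Y .
\end{equation}
Put $H_1(s):=H(s)\tilde\Phi(1+s)/\tilde\Phi(1)$. By Mellin inversion, the completed expression is $\mathcal N\mathcal I$, where
\begin{equation}\label{equ:calI}
\mathcal I:=\frac1{(2\pi i)^{j+1}}\int\cdots\int\mathcal Z(s,\bz)\,T^sH_1(s)\frac{ds}s\prod_i\mathcal P(z_i)\,dz_i .
\end{equation}
The integrals are over any vertical lines with positive real parts. Since $\bpsi'=\bpsi$ in Cases I--III,
\[
\mathcal Z(s,\bz)=\prod_{p\nmid rq}\Bigg(\frac1{p+1}+\frac p{2(p+1)}\sum_{\sigma=\pm1}\prod_i\frac{1-\sigma\psi_i(p)p^{-\frac12-z_i}}{1-\sigma\psi_i(p)p^{-\frac12-s}}\Bigg).
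\]
The terms of odd degree cancel in the sum over $\sigma$. Comparing the terms of degree two, we find that
\begin{equation}\label{equ:Zfactor}
\mathcal Z(s,\bz)=\mathcal E(s,\bz)\,\frac{\prod_{i\leq i'}L_r(1+2s,\psi_i\psi_{i'})\prod_{i<i'}L_r(1+z_i+z_{i'},\psi_i\psi_{i'})}{\prod_{i,i'}L_r(1+s+z_i,\psi_i\psi_{i'})},
\end{equation}
where $\psi_i\psi_{i'}$ is taken modulo $q$. When all real parts are at least $-\frac18$, the Euler factors of $\mathcal E$ are $1+O(p^{-3/2})$. So $\mathcal E$ is holomorphic and bounded there, uniformly in $\psi$. If $z_i=s$ for all $i$, then both $\mathcal Z$ and the quotient in \eqref{equ:Zfactor} equal $1$. Hence $\mathcal E(0,\mathbf 0)=1$.

Take $\Re(z_i)=\frac1{10}+\eps$, and move the $s$-contour to $\Re(s)=-\frac1{10}$. The denominator of \eqref{equ:Zfactor} stays in its region of absolute convergence, so the only pole crossed is at $s=0$. On the new line the convexity bound gives $L_r(1+2s,\psi^{\pm2})\ll(q|s|)^{1/10+\eps}$. There are one, two and three such factors in Cases I, II and III. The new integral is therefore $O(Q^\eps W^{1/10})$, where respectively
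\[
W=\frac{qY}T,\qquad W=\frac{q^2Y^2}T=\frac{TY^2}{D^2},\qquad W=\frac{q^3Y^2}T=\frac{TY^2}{D^2}.
\]
In each case $W\leq Q^{-\eta}$ by \eqref{equ:sizes}, so this contribution is negligible.

Let $\mathcal R(\bz)$ be the residue of $\mathcal Z(s,\bz)T^sH_1(s)/s$ at $s=0$. It is holomorphic for $\Re(z_i)>0$, and we move to the lines $\Re(z_i)=1/\log Y$. There $\mathcal R(\bz)\ll\LL^{O(1)}$, by the Euler products and the standard bounds $L(1,\psi^2),L'(1,\psi^2)\ll\LL^2$. Since $\log Y\asymp\LL$, \eqref{equ:P} allows us to restrict to $|z_i|\leq\LL^{-9/10}$ with an error $O(\LL^{-1})$.

For $|z|\leq2\LL^{-9/10}$, Lemma \ref{lem:regular} and the bound $\sum_{p\mid rq}p^{-1/2}\log p\ll\LL^{1/2}$ give
\begin{align*}
L_r(1+z,\psi^{\pm2})&=L_r(1,\psi^{\pm2})\big(1+O(\LL^{-\frac1{10}})\big),\\
zL_r(1+z,\psi\bar\psi)&=\frac{\phi(rq)}{rq}\big(1+O(\LL^{-\frac1{10}})\big).
\end{align*}
Each character occurs equally often in the numerator and the denominator of \eqref{equ:Zfactor}, so the leading constants cancel. Thus in the polydisc $|s|,|z_i|\leq\LL^{-9/10}$ we have
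\[
\mathcal Z(s,\bz)H_1(s)=\mathcal H(s,\bz)\times
\begin{cases}
1&\text{in Cases I and III},\\[2pt]
\dfrac{(s+z_1)(s+z_2)}{2s(z_1+z_2)}&\text{in Case II},
\end{cases}
\]
where $\mathcal H$ is holomorphic and $\mathcal H=1+O(\LL^{-1/10})$. By Cauchy's formula, $\partial_s\mathcal H(0,\bz)\ll\LL^{4/5}$. It follows that $\mathcal R(\bz)=1+O(\LL^{-1/10})$ in Cases I and III. In Case II, where $T=Q$, we get
\[
2\mathcal R(\bz)=1+\frac{z_1z_2}{z_1+z_2}\LL+O\Big(\LL^{-\frac1{10}}\big(1+|z_1z_2|\LL^2\big)\Big).
\]
By \eqref{equ:P}, the error terms contribute $O(\LL^{-1/10})$ to \eqref{equ:calI}, and we may extend the integrals of the main terms back to the full lines. Finally $\frac1{2\pi i}\int\mathcal P(z)dz=P(0)=1$, and writing $(z_1+z_2)^{-1}=\int_1^\infty x^{-z_1-z_2-1}dx$ shows that
\[
\frac1{(2\pi i)^2}\iint\frac{z_1z_2}{z_1+z_2}\mathcal P(z_1)\mathcal P(z_2)\,dz_1dz_2=\frac1{\log Y}\int_0^1P'(x)^2dx .
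\]
Hence $\mathcal I=\mathfrak m+O(\LL^{-1/10})$.
\end{proof}

\section{Upper bound for $S_N(k\neq0)$}\label{sec:nonzero}

Fix $a$ and $e$ in \eqref{equ:SN}, and put $c:=a^2e$. After Poisson summation, the unimodular factor that depends on $m$ is
\[
\omega(m)\leg{\pm ehf}m\cdot\epsilon_m\,e\left(\frac{kv\,\overline{cfm}}h\right).
\]
The first two factors form a character modulo $hq'$. The last two depend only on $m$ modulo $h$, and we expand them into characters modulo $h$, with coefficients of modulus at most $1$. We may therefore replace the whole factor by $\lambda(m)$, where $\lambda$ runs over a set of at most $h$ characters modulo $hq'$ that does not depend on $k$.

At the primes dividing $q'$, the character $\lambda$ agrees with $\omega$ up to a real character. So in all four cases $\psi_i\lambda$ agrees there with $\psi$ or $\bar\psi$ up to a real character. As $q'>1$,
\begin{equation}\label{equ:nonreal}
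\psi_i\lambda\ \text{ is not real.}
\end{equation}

For $\Re(w)>0$ let $\varphi_\pm(s,w):=\int_0^\infty\widehat{\Phi_s}(\pm y)y^{w-1}dy$. This function is holomorphic. For $0\leq\Re(s)\leq2$ and $\frac12\leq\Re(w)\leq2$, integration by parts gives
\[
\varphi_\pm(s,w)\ll_C(1+|s|)^{C+3}(1+|w|)^{-C}
\]
for every integer $C\geq0$. By Mellin inversion, the contribution of $a,e,\lambda$ to $S_N(k\neq0)$ is
\begin{equation}\label{equ:offdiag}
\ll\frac D{cf^{1/2}}\sum_{k\neq0}\Bigg|\int_{(2)}\int_{(\frac12)}Z_k(1+s-w,1-w)\left(\frac{chf}{|k|D}\right)^wT^s\varphi_\pm(s,w)H(s)\,dw\frac{ds}s\Bigg|,
\end{equation}
where the sign is that of $k$, and
\[
Z_k(x,y):=\sum_{\substack{\bn,\bl\\(m,arq)=1}}\frac{B(\bn,\bl)\lambda(m)}{\prod_in_i^x\ell_i^y}\,\frac{G_k(m)}{m^{1/2}} .
\]

\begin{lem}\label{lem:Zk}
For $k\neq0$, the function $Z_k(x,y)$ is holomorphic for $\Re(x)>\frac12$ and all $y$, with polynomial growth in vertical strips. If $\Re(x)=\frac12+\eps$, $-1\leq\Re(y)\leq\frac12$ and $K\geq1$, then
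\[
\sum_{0<|k|\leq K}|Z_k(x,y)|\ll(QK)^\eps|x|(1+|y|)^4\,Y^{1-2\Re(y)}\left(K+(qK)^{\frac12}Y\right).
\]
\end{lem}

\begin{proof}
Write $4k=k_1k_2^2$ with $k_1$ a fundamental discriminant and $k_2\geq1$. We first omit the weights $P$ and give each $\ell_i$ its own variable $y_i$. Define $R_k$ by
\begin{equation}\label{equ:Rk}
\begin{split}
\sum_{\substack{\bn,\bl\\(m,arq)=1}}\frac{G_k(m)}{m^{1/2}}&\prod_i\frac{\psi_i\lambda(n_i)}{n_i^x}\frac{\mu(\ell_i)\psi_i'\lambda(\ell_i)}{\ell_i^{y_i}}\\
&=R_k(x,\mathbf y)\prod_i\frac{L(x,\psi_i\lambda\xi_{k_1})}{L(y_i,\psi_i'\lambda\xi_{k_1})}.
\end{split}
\end{equation}
By Lemma \ref{lem:Gauss}, the left side is an Euler product. We estimate the sum of the absolute values of the terms in each Euler factor of $R_k$, when $x$ and the $y_i$ have real part at least $\frac12+\eps$.

If $p\nmid arqk$, the factor on the left of \eqref{equ:Rk} is
\[
1+\xi_{k_1}(p)\sum_i\left(\frac{\psi_i\lambda(p)}{p^x}-\frac{\psi_i'\lambda(p)}{p^{y_i}}\right).
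\]
So the factor of $R_k$ has no linear terms, and its absolute sum is $1+O(p^{-1-2\eps})$.

If $p\mid arq$, the factor on the left is $1$. If $p\mid k$ and $p\nmid arq$, it involves only $m=p^\beta$ with $\beta\leq\operatorname{ord}_p(k)+1$, and each term has modulus at most $1$. In both cases the absolute sum for $R_k$ is $O((\operatorname{ord}_p(k)+2)^4)$.

Therefore $R_k(x,\mathbf y)=\sum_{\mathbf g}R_k(x;\mathbf g)\prod_ig_i^{-y_i}$, where each $R_k(x;\mathbf g)$ is holomorphic for $\Re(x)>\frac12$. Moreover, for $\Re(x)\geq\frac12+\eps$,
\begin{equation}\label{equ:Rbound}
\sum_{g_1,\dots,g_j\leq Y}|R_k(x;\mathbf g)|\prod_ig_i^{-\frac12}\ll(Q|k|)^\eps .
\end{equation}
Compare the coefficients of $\prod_i\ell_i^{-y_i}$ in \eqref{equ:Rk}, and restore the weights. This gives
\begin{equation}\label{equ:Zk}
\begin{split}
Z_k(x,y)=\sum_{g_1,\dots,g_j\leq Y}&R_k(x;\mathbf g)\prod_i\Bigg(L(x,\psi_i\lambda\xi_{k_1})\\
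&\times\sum_{\ell\leq Y}\frac{\mu(\ell)\psi_i'\lambda\xi_{k_1}(\ell)}{(g_i\ell)^y}P\left(\frac{\log g_i\ell}{\log Y}\right)\Bigg).
\end{split}
\end{equation}
The sums are finite, and the $L$-functions are entire by \eqref{equ:nonreal}. This proves the first assertion.

To separate $g_i$ from $\ell$, put $V(t):=e^{(\frac12-y)(t-\log Y)}P(t/\log Y)$. This function is supported in an interval of length $O(\LL)$ on which $t\leq\log Y$. Since $\Re(y)\leq\frac12$, we have $V,V''\ll(1+|y|)^2$. By Fourier inversion there is a function $V^*$ with $\int|V^*(t)|dt\ll(1+|y|)^2\LL$ such that
\[
(g\ell)^{-y}P\left(\frac{\log g\ell}{\log Y}\right)=Y^{\frac12-y}\int_{-\infty}^\infty V^*(t)(g\ell)^{-\frac12+it}dt .
\]
Inserting this in \eqref{equ:Zk} and using \eqref{equ:Rbound}, we get
\[
Z_k(x,y)\ll(Q|k|)^\eps Y^{1-2\Re(y)}\prod_i\int_{-\infty}^\infty\Big|V^*(t)L(x,\psi_i\lambda\xi_{k_1})\sum_{\ell\leq Y}\frac{\mu(\ell)\psi_i'\lambda\xi_{k_1}(\ell)}{\ell^{\frac12-it}}\Big|dt .
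\]
For each $k_2\leq2K^{1/2}$, sum over $|k_1|\leq4K/k_2^2$ using the Cauchy--Schwarz inequality and Lemma \ref{lem:mean} with $q_1=hq'$. The products of integrals contribute
\[
\ll(QK)^\eps|x|(1+|y|)^4\left(\frac K{k_2^2}+\frac{(qK)^{1/2}Y}{k_2}\right).
\]
Summing over $k_2$ completes the proof.
\end{proof}

\begin{lem}\label{lem:nonzero}
In all four cases, $S_N(k\neq0)\ll Q^\eps A(Tf)^{\frac12}Y$.
\end{lem}

\begin{proof}
Put $K_0:=cfTY^2/D$. By \eqref{equ:sizes}, $qY^2\ll K_0\ll Q^{O(1)}$. Split the sum in \eqref{equ:offdiag} into dyadic ranges $K\leq|k|<2K$. Let $b=\frac12$ if $K\leq K_0$, and $b=2$ otherwise. Move the contours to
\[
\Re(w)=b,\qquad \Re(s)=b-\tfrac12+\eps .
\]
This can be done within the region $\Re(s)>0$, $\Re(w)>0$, $\Re(1+s-w)>\frac12$, so no poles are crossed. By Lemma \ref{lem:Zk} and the decay of $\varphi_\pm$ and $H$, the dyadic range contributes
\begin{align*}
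&\ll(QK)^\eps\frac D{cf^{1/2}}\left(\frac{cf}{KD}\right)^bT^{b-\frac12}Y^{2b-1}\left(K+(qK)^{\frac12}Y\right)\\
&\ll(QK)^\eps\frac D{c(Tf)^{1/2}Y}\left(\frac{K_0}K\right)^b\left(K+(KK_0)^{\frac12}\right).
\end{align*}
The sum over dyadic $K$ is
\[
\ll Q^\eps\frac{DK_0}{c(Tf)^{1/2}Y}=Q^\eps(Tf)^{\frac12}Y .
\]
There are $O(Q^\eps A)$ choices of $a$, $e$ and $\lambda$, which gives the lemma.
\end{proof}

\section{Upper bound for $S_R$}\label{sec:tail}

\begin{lem}\label{lem:tail}
In all four cases, $S_R\ll Q^\eps(D/A+Q^{\frac12}Y)$.
\end{lem}

\begin{proof}
Write $d=d_0c^2$ with $d_0$ square-free. Then $a^2\mid d$ if and only if $a\mid c$. So the sum of $\mu(a)$ over $a>A$ with $a^2\mid d$ is $O(Q^\eps)$, and it vanishes unless $c>A$. Also $\chi_d(m)=\chi_{d_0}(m)$ if $(m,c)=1$, and $\chi_d(m)=0$ otherwise.

The $L$-functions in \eqref{equ:I} are entire, because $\psi$ is not real. Move the contour to $\Re(s)=\eps$, and restore the Euler factors at the primes dividing $rc$ at a cost $O(Q^\eps)$. This gives
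\[
S_R\ll Q^\eps\sum_{A<c\leq\sqrt{2D}}\int_{(\eps)}\sum_{\substack{d_0\leq2D/c^2\\ d_0\text{ odd}}}\mu^2(d_0)\prod_i\big|L(\tfrac12+s,\psi_i\chi_{d_0})M_c(\psi_i'\chi_{d_0})\big|\,|H(s)\,ds|,
\]
where $M_c$ is the mollifier with the extra condition $(\ell,c)=1$. We have $\chi_{d_0}=\xi_k$ with $k=(-1)^{(d_0-1)/2}d_0$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:mean},
\[
S_R\ll Q^\eps\sum_{A<c\leq\sqrt{2D}}\left(\frac D{c^2}+\frac{(qD)^{1/2}Y}c\right)\ll Q^\eps\left(\frac DA+Q^{\frac12}Y\right).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm-moments}}\label{sec:proof}

Put $\mathfrak m=0$ in Case IV. By \eqref{equ:split}, \eqref{equ:sizes} and Lemmas \ref{lem:zero}, \ref{lem:nonzero} and \ref{lem:tail}, in every case
\[
S=\mathcal N\big(\mathfrak m+O(\LL^{-\frac1{10}})\big)+O\Big(DQ^\eps\big(A^{-1}+AQ^{-\frac\eta2}\big)\Big).
\]
We choose $A=Q^{\eta/4}$. Since $\mathcal N\gg D/\LL$, it follows that
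\[
\frac S{\mathcal N}=\mathfrak m+O(\LL^{-\frac1{10}}).
\]
Substituting the values of $\mathfrak m$ in \eqref{equ:relation} gives \eqref{equ:first}, \eqref{equ:second} and \eqref{equ:square}. This proves Theorem \ref{thm-moments}.

\end{document}
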